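\documentclass{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bu}{\boldsymbol{u}}

\begin{document}

\title{Digit Changes of Algebraic Numbers and\\ Transcendence of Sparse Series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of digit changes among the first $N$ base-$b$ digits of a real algebraic irrational $\alpha$. Bugeaud and Evertse showed that this number is at least $(\log N)^{3/2-o(1)}$. We obtain a lower bound that is a positive power of $N$ whenever there is a prime $p\nmid b$ such that all primes of $\mathbb{Q}(\alpha)$ above $p$ are ramified. In base $2$ this covers every quadratic irrational outside $\mathbb{Q}(\sqrt2)$. With no hypothesis on $\alpha$ we obtain the bound $(\log N)^{3-o(1)}$.

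We also prove that $\sum_k a_k\beta^{-n_k}$ is transcendental whenever the gaps $n_{k+1}-n_k$ grow faster than every power of $k$. Here $\beta>1$ is an integer, a Pisot number, or a Salem number, and the $a_k$ are bounded non-zero integers of arbitrary sign. The proofs apply the Frobenius map to the partial sums of an expansion and do not use the Subspace Theorem.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The conjecture of Borel on normality and that of Hartmanis and Stearns on real-time computation both predict that an algebraic irrational has a complicated sequence of digits. Two combinatorial measures are commonly used to gauge progress. The first is the number $p(n)$ of factors of length $n$. Adamczewski, Bugeaud, and Luca~\cite{ABL,AB} used the Subspace Theorem to show that $p(n)$ is superlinear, and quantitative forms of that theorem gain a power of $\log n$ for infinitely many $n$~\cite{BE,St}. The second is the number $D(N)$ of \emph{digit changes}, that is, of indices $n<N$ at which the digits $u_n$ and $u_{n+1}$ differ. In base $2$ this counts the occurrences of the blocks $01$ and $10$. One expects $D(N)$ to grow linearly. Improving on~\cite{Bu}, Bugeaud and Evertse~\cite[Theorem 3.1]{BE} proved that
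\begin{equation}
  D(N)\gg (\log N)^{3/2}(\log\log N)^{-1/2}
  \label{eq:BE}
\end{equation}
for every real algebraic irrational and every integer base. We know of no better general bound in the literature.

Much more is known about the number of \emph{non-zero} digits. Bailey, Borwein, Crandall, and Pomerance~\cite{BBCP} showed that a number of degree $d\geq 2$ has $\gg N^{1/d}$ ones among its first $N$ binary digits. Consequently $\sum_k 2^{-n_k}$ is transcendental if $n_k$ grows faster than every power of $k$. Their argument substitutes the expansion into the minimal polynomial, and it needs the digits to be non-negative in order to rule out cancellation. Counting digit changes amounts to counting the non-zero terms of the sequence $u_{n+1}-u_n$, which takes both signs. Kaneko~\cite{K1} got around this in a special case. He proved $D(N)\gg N^{1/d}$ in base $2$ when some odd prime divides all coefficients of the minimal polynomial except the constant one; see~\cite{K2,KK} for other bases. His condition holds for $1/\sqrt3$, but not for $\sqrt3$ or for any other algebraic integer.

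In this paper we develop a method that tolerates digits of arbitrary sign. It gives three results.

First, let $\alpha$ be a real algebraic number, and suppose that there is a prime $p$, not dividing the base, such that all primes of $\mathbb{Q}(\alpha)$ above $p$ are ramified. Then
\[ D(N)\gg N^{c}\quad\text{for some explicit } c>0 \]
(Theorems~\ref{thm:power} and~\ref{thm:changes}). For example, in base $2$ we can take $c=1/4$ for $\sqrt3$ and $c=1/6$ for the golden ratio. The hypothesis depends only on the field $\mathbb{Q}(\alpha)$. For a given base, it holds for all but finitely many Galois fields of each degree, and in particular for all but finitely many quadratic fields.

Second, for \emph{every} real algebraic irrational we double the exponent of $\log N$ in~\eqref{eq:BE}, obtaining
\[ D(N)\gg (\log N)^{3}(\log\log N)^{-4} \]
(Theorems~\ref{thm:general} and~\ref{thm:changes}).

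Third, we prove a transcendence criterion of the same kind as that of~\cite{BBCP}, with no positivity assumption. If the gaps $n_{k+1}-n_k$ grow faster than every power of $k$, then $\sum_k a_k\beta^{-n_k}$ is transcendental for every bounded sequence of non-zero integers $a_k$ (Theorem~\ref{thm:trans}). The base $\beta$ may be an integer, a Pisot number, or a Salem number. The Subspace Theorem also allows arbitrary signs, but it needs far sparser exponents. Corvaja and Zannier~\cite{CZ} treat exponents of geometric growth, and the method of~\cite{BE} reaches exponents growing like $\exp(k^{\eta})$ with $\eta>2/3$. Our criterion applies already to $n_k=\lfloor k^{\log\log k}\rfloor$.

Our starting point was the work of Luca, Ouaknine, and Worrell~\cite{LOW} on Sturmian numbers. They deduce transcendence from the fact that a sequence and its shifts have few mismatches. Their shifts grow, their base is any algebraic number of modulus greater than one, and the number of mismatches is bounded. Here the shift is fixed and the base is restricted, but the number of mismatches can be as large as a power of $N$. Neither result contains the other.

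The method is as follows. As in~\cite{BBCP}, if $\alpha$ has a sparse expansion then substituting it into the minimal polynomial of $\alpha$ gives a series whose partial sums are nearly all zero. As in~\cite{K1}, we reduce modulo a prime. The new step is to apply the identity $x(z)^p=x(z^p)$, familiar from Christol's theorem~\cite{CKMR}, to these partial sums. It has two consequences. The first is that a sparse expansion which is nilpotent modulo $p$ can be divided by $p$, and this is incompatible with ramification. The second is that the partial sums modulo $p$ are nearly invariant under dilation by a power of $p$. This symmetry yields the other two results.

We do not obtain a power lower bound for all algebraic irrationals. For $\sqrt2$ in base $2$, and for numbers of degree at least three whose field has squarefree discriminant, only the second and third results apply.

\section{Preliminaries}
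\label{sec:prelim}

Throughout, the \emph{base} $\beta>1$ is a real algebraic integer whose other conjugates lie in the closed unit disc. Thus $\beta$ is a rational integer, a Pisot number, or a Salem number. Write $K:=\mathbb{Q}(\beta)$ and let $\cO$ be its ring of integers. For a non-zero prime ideal $\fp$ of $\cO$, let $\cO_\fp\subseteq K$ be the localisation at $\fp$. A bar denotes reduction modulo $\fp$.

Let $\bu=\langle u_n\rangle_{n=0}^\infty$ be a sequence over a finite alphabet $A\subseteq K$ that has infinitely many non-zero terms. Define
\[ S_\beta(\bu):=\sum_{n=0}^\infty \frac{u_n}{\beta^n}
   \qquad\text{and}\qquad
   t(N):=\#\{n<N: u_n\neq 0\}\,. \]
Scaling $\bu$ changes neither $t(N)$ nor the field $K(S_\beta(\bu))$, so we assume that $A\subseteq\cO$. We always take $N$ large enough that $t(N)\geq 2$. Implied constants may depend on $\beta$ and $\bu$.

We use Dirichlet's approximation theorem in the following form. Given $m$ real numbers and an integer $E\geq 2$, there is an integer $1\leq Q\leq E^m$ whose product with each of them is within $1/E$ of an integer. We need two further classical results, both in Section~\ref{sec:general}.

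\begin{theorem}[Jordan, Chebotarev]
\label{thm:cheb}
Let $P\in\cO[X]$ be irreducible over $K$ and of degree $d\geq2$. For large $y$ there are $\gg y/\log y$ rational primes $p\leq y$ such that $K$ has a prime $\fp$ with residue field $\bF_p$ for which $\bar P$ has degree $d$ and no root in $\bF_p$.
\end{theorem}

Indeed, some element of the Galois group of $P$ fixes no root. Hence the primes $\fp$ for which $\bar P$ has no root have positive density (see~\cite{Serre}), while the primes of residue degree greater than one have density zero.

\begin{theorem}[Baker and W\"ustholz~\cite{BW}]
\label{thm:baker}
Let $p_1,\ldots,p_m$ be distinct primes, let $B\geq3$, and let $b_1,\ldots,b_m$ be integers of absolute value at most $B$, not all zero. Then
\[ \log|b_1\log p_1+\cdots+b_m\log p_m|\geq -C_m(\log p_1)\cdots(\log p_m)\log B\,, \]
where $C_m$ depends only on $m$.
\end{theorem}

\section{Sparse Series}
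\label{sec:sparse}

Let $x=\sum_n x_nz^n$ be a formal power series over a field. Denote its partial sums by $x[T]:=x_0+\cdots+x_T$ and define
\[ t_N(x):=\#\{n<N:x_n\neq0\},\qquad e_N(x):=\#\{T<N:x[T]\neq0\}\,. \]
We think of $x$ as sparse if $t_N(x)$ is small and as negligible if $e_N(x)$ is small. Moving one term of $x$ from exponent $n$ to exponent $n'$ alters at most $|n-n'|$ partial sums.

Both quantities are subadditive and are unchanged when $x$ is multiplied by a non-zero scalar. Clearly $t_N(xy)\leq t_N(x)t_N(y)$. Since $e_N(x)=t_N(x/(1-z))$, we also have
\begin{equation}
  e_N(xy)\leq t_N(x)\,e_N(y)\,.
  \label{eq:ideal}
\end{equation}
It follows that if $G$ is a polynomial of degree at most $m$, and $t_N(x),t_N(y)\leq\tau$ with $\tau\geq1$, then
\begin{equation}
  t_N(G(x))\leq(m+1)\tau^m
  \qquad\text{and}\qquad
  e_N(G(x)-G(y))\leq m^2\tau^{m-1}e_N(x-y)\,.
  \label{eq:poly}
\end{equation}
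For a positive integer $q$, the $T$-th partial sum of $x(z^q)$ is $x[\lfloor T/q\rfloor]$. Hence
\begin{equation}
  e_N(x(z^q))\leq e_{qN}(x(z^q))=q\,e_N(x)\,.
  \label{eq:dilate}
\end{equation}

With the sequence $\bu$ we associate the series
\[ f:=\sum_{n=0}^\infty u_n\beta^{-n}z^n\,. \]
Its partial sums are the truncations of $S_\beta(\bu)$, and $t_N(f)=t(N)$. It lies in $\cO_\fp[[z]]$ whenever $\fp\nmid\beta$. The next proposition is a form of the gap argument of~\cite{BBCP}. It is the only place where we use the assumption on the conjugates of $\beta$.

\begin{proposition}
\label{prop:gap}
Fix a polynomial $G\in K[X]$ of degree $m\geq1$ that vanishes at $S_\beta(\bu)$. Then
$e_N(G(f))=O(t(N)^m\log t(N))$. If $\beta\in\mathbb{Z}$ then the logarithmic factor can be omitted.
\end{proposition}
\begin{proof}
We may assume that $G\in\cO[X]$. Write $t:=t(N)$, $U(z):=\sum_{n<N}u_nz^n$, and $G(U)=\sum_n c_nz^n$. Only $O(t^m)$ of the $c_n$ are non-zero, and $\sum_n|\sigma(c_n)|=O(t^m)$ for every embedding $\sigma$ of $K$ in $\mathbb{C}$. For $T<N$ the number
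\[ h_T:=\beta^T\,G(f)[T]=\sum_{n\leq T}c_n\beta^{T-n} \]
lies in $\cO$, and $\sigma(h_T)=O(t^m)$ for every embedding $\sigma$ other than the identity. Since $U(1/\beta)$ is within $O(\beta^{-N})$ of the root $S_\beta(\bu)$, we have $\sum_nc_n\beta^{-n}=O(\beta^{-N})$. Therefore
\begin{equation}
  |h_T|\leq\sum_{n>T}|c_n|\beta^{T-n}+O(\beta^{T-N})\,.
  \label{eq:carry}
\end{equation}
If $\beta\in\mathbb{Z}$ then summing~\eqref{eq:carry} over $T<N$ gives $\sum_{T<N}|h_T|=O(t^m)$. This bounds the number of non-zero integers $h_T$. In general, a non-zero $h_T$ has norm of absolute value at least one, and so $|h_T|\geq t^{-O(1)}$. By~\eqref{eq:carry}, $T$ is then within $O(\log t)$ either of $N$ or of an index $n$ with $c_n\neq0$.
\end{proof}

We now turn to the two consequences of the Frobenius map. The first says that if a power of a sparse series is negligible modulo $\fp$, then the series is divisible by $\fp$ up to a negligible error.

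\begin{proposition}
\label{prop:divide}
Let $\fp$ be a prime of $K$ above $p$, with uniformiser $\varpi$. Let $d\geq1$ and let $q\geq d$ be a power of $p$. For every $x\in\cO_\fp[[z]]$ there is $y\in\cO_\fp[[z]]$ such that for all $N$,
\[ t_N(y)\leq t_N(x)\qquad\text{and}\qquad
   e_N(x-\varpi y)\leq t_{qN}(x)^{q-d}\,e_{qN}(\bar x^{\,d})\,. \]
\end{proposition}
\begin{proof}
Define $y$ through its partial sums: $y[T]:=x[T]/\varpi$ if $\bar x[T]=0$, and $y[T]:=0$ otherwise. Then $y_n=0$ whenever $x_n=0$, and $e_N(x-\varpi y)=e_N(\bar x)$.

In characteristic $p$ we have $\bar x^{\,q}=\sum_n\bar x_n^{\,q}z^{qn}$. The $T$-th partial sum of this series is the $q$-th power of $\bar x[\lfloor T/q\rfloor]$. Hence, by~\eqref{eq:ideal},
\[ q\,e_N(\bar x)=e_{qN}(\bar x^{\,q})\leq t_{qN}(x)^{q-d}\,e_{qN}(\bar x^{\,d})\,.\qedhere \]
\end{proof}

The second consequence is that the partial sums of a sparse expansion of an algebraic number are self-similar modulo each prime.

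\begin{proposition}
\label{prop:similar}
Suppose that $S_\beta(\bu)$ is algebraic of degree $d$ over $K$. Let $\fp\nmid\beta$ have residue field $\bF_\ell$ and put $q:=\ell^{\,d!}$. Then
\[ e_N\big(\bar f(z^q)-\bar f\,\big)=O\big(\ell q\;t(\ell^dN)^{(\ell+1)d}\big)\,, \]
with an implied constant independent of $\fp$.
\end{proposition}
\begin{proof}
Put $N':=\ell^dN$ and $t:=t(N')$. Let $P$ be the minimal polynomial of $S_\beta(\bu)$ over $K$, scaled so that $P\in\cO_\fp[X]$ and $\bar P\neq0$. Scaling does not affect $e_{N'}(P(f))$, so Proposition~\ref{prop:gap} gives $e_{N'}(\bar P(\bar f))=O(t^{d+1})$ uniformly in $\fp$. If $\bar P$ is constant, this says that $N'=O(t^{d+1})$ and there is nothing to prove.

Otherwise put $R_0:=X$ and let $R_{j+1}$ be the remainder of $R_j^\ell$ on division by $\bar P$. Each quotient has degree less than $\ell d$. By~\eqref{eq:ideal} and~\eqref{eq:poly} there is thus $B=O(\ell\,t^{(\ell+1)d})$ such that
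$e_{N'}\big((R_j^\ell-R_{j+1})(\bar f)\big)\leq B$ for all $j$.

Define $x_j:=\bar f(z^{\ell^j})-R_j(\bar f)$, so that $x_0=0$. In $\bF_\ell[[z]]$, substituting $z^\ell$ for $z$ is the same as taking $\ell$-th powers. Therefore
\[ x_{j+1}=x_j(z^\ell)+(R_j^\ell-R_{j+1})(\bar f)\,. \]
By~\eqref{eq:dilate} we have $e_{N'}(x_{j+1})\leq\ell\,e_{N'}(x_j)+B$, and so $e_{N'}(x_j)\leq\ell^jB$.

Every irreducible factor of $\bar P$ has degree dividing $d!$ and multiplicity at most $\ell^d$. Hence $\bar P$ divides $(X^q-X)^{\ell^d}$, which means that $R_{d+d!}=R_d$. We conclude that
\[ \ell^d\,e_N\big(\bar f(z^q)-\bar f\,\big)=e_{N'}(x_{d+d!}-x_d)\leq2q\ell^dB\,.\qedhere \]
\end{proof}

\begin{example}
\label{ex:AS}
Over $\bF_2$, the series $x=z+z^2+z^4+z^8+\cdots$ satisfies $x^2+x+1=1+z$. Thus $t_N(x)=O(\log N)$ and $e_N(x^2+x+1)=1$. The partial sums of $x$ alternate between $1$ and $0$ on successive dyadic intervals, so they are eventually invariant under dilation by $4$, as in Proposition~\ref{prop:similar}. This shows that a polynomial with no root modulo a prime can still have a sparse approximate root. It is the reason that Theorem~\ref{thm:power} asks for a ramified prime.
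\end{example}

\section{A Power Lower Bound}
\label{sec:power}

\begin{theorem}
\label{thm:power}
Suppose that $\alpha:=S_\beta(\bu)$ is algebraic and that $K$ has a prime $\fp\nmid\beta$ such that every prime of $K(\alpha)$ above $\fp$ is ramified over $K$. Then there is $c>0$ such that $t(N)\gg N^c$.
\end{theorem}
\begin{proof}
Let $d:=[K(\alpha):K]$, let $p$ be the prime below $\fp$, and let $q$ be the least power of $p$ with $q\geq d$. Let $\varpi$ be a uniformiser of $\cO_\fp$. Extend the $\fp$-adic valuation to an algebraic closure of $K$, normalised so that $\varpi$ has valuation $1$.

By the Chinese remainder theorem there is $\gamma\in K(\alpha)$ that is a uniformiser at every prime above $\fp$. These primes are all ramified, so every conjugate of $\gamma$ over $K$ has valuation strictly between $0$ and $1$. Choose $a\geq0$ and $R\in\cO_\fp[X]$ such that
\[ \varpi^a\gamma=R(\alpha)\,, \]
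and put $\delta:=\deg R\geq1$.

For $0\leq j\leq a$ let $P_j$ be the characteristic polynomial of $\varpi^j\gamma$ for the extension $K(\alpha)/K$. Let $P_{-1}$ be the characteristic polynomial of $\gamma/\varpi$, divided by its constant term. For $j\geq0$ the roots of $P_j$ have positive valuation, whereas those of $P_{-1}$ have negative valuation. All these polynomials therefore lie in $\cO_\fp[X]$, and
\begin{equation}
  \bar P_j=X^d\quad(0\leq j\leq a),\qquad\quad \bar P_{-1}=1\,.
  \label{eq:reductions}
\end{equation}
Moreover $P_{j-1}(X)$ is a non-zero scalar multiple of $P_j(\varpi X)$.

Put $x_a:=R(f)$. For $j=a,a-1,\ldots,0$, let $x_{j-1}$ be the series obtained from $x_j$ by Proposition~\ref{prop:divide}. For $-1\leq j\leq a$ define
\[ N_j:=q^{j+1}\lfloor N/q^{a+1}\rfloor\qquad\text{and}\qquad E_j:=e_{N_j}(P_j(x_j))\,. \]
By~\eqref{eq:poly} there is $\tau=O(t(N)^\delta)$, $\tau\geq1$, such that $t_N(x_j)\leq\tau$ for all $j$. Proposition~\ref{prop:gap}, applied to $P_a\circ R$, gives $E_a=O(t(N)^{\delta d}\log t(N))$.

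Let $0\leq j\leq a$. By~\eqref{eq:reductions} we have $e_{N_j}(\bar x_j^{\,d})\leq E_j$, and so
\[ e_{N_{j-1}}(x_j-\varpi x_{j-1})\leq\tau^{q-d}E_j\,. \]
Using~\eqref{eq:poly} we deduce that
\[ E_{j-1}=e_{N_{j-1}}\big(P_j(\varpi x_{j-1})\big)\leq E_j+d^2\tau^{d-1}\cdot\tau^{q-d}E_j=O(\tau^{q-1}E_j)\,. \]
On the other hand, since $\bar P_{-1}=1$, every partial sum of $P_{-1}(x_{-1})$ is congruent to $1$ modulo $\fp$. Thus $E_{-1}=N_{-1}\gg N$. Combining the estimates,
\begin{equation}
  N\ll t(N)^{\delta(d+(a+1)(q-1))}\log t(N)\,,
  \label{eq:explicit}
\end{equation}
where the logarithmic factor can be omitted if $\beta\in\mathbb{Z}$.
\end{proof}

\section{A Lower Bound for All Algebraic Numbers}
\label{sec:general}

When no suitable ramified prime is available, we use Proposition~\ref{prop:similar} for many primes at once. Each prime forces many approximate geometric progressions into the support of $\bu$, and progressions that belong to different primes have little overlap.

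\begin{theorem}
\label{thm:general}
If $S_\beta(\bu)$ is algebraic and does not lie in $K$, then
\[ t(N)\gg\frac{(\log N)^3}{(\log\log N)^4}\,. \]
\end{theorem}
\begin{proof}
Let $P\in\cO[X]$ be a minimal polynomial of $S_\beta(\bu)$ over $K$, of degree $d\geq2$. Let $N$ be large and put
\[ t:=t(N^2),\qquad L:=\frac{\log N}{\log\log N},\qquad M:=\lfloor N^{1/2}\rfloor,\qquad\rho:=\lfloor N^{1/5}\rfloor\,. \]
By monotonicity it suffices to show that $t\gg L^3/\log\log N$. We may therefore assume that $t\leq(\log N)^3$.

By Theorem~\ref{thm:cheb} there is a set $\mathcal{P}$ of $\gg L/\log\log N$ primes $p$, with $4d<p\leq L/(40d)$, that has the following property. Each $p\in\mathcal{P}$ lies below a prime $\fp\nmid\beta$ with residue field $\bF_p$ for which $\bar P$ has degree $d$ and no root in $\bF_p$. For $p\in\mathcal{P}$ put $q=q_p:=p^{d!}\leq(\log N)^{d!}$. Since $t^{(p+1)d}\leq N^{3/40+o(1)}$, Propositions~\ref{prop:gap} and~\ref{prop:similar} give
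\begin{equation}
  e_N(\bar P(\bar f))\leq N^{1/10}\qquad\text{and}\qquad e_N\big(\bar f(z^q)-\bar f\,\big)\leq N^{1/10}\,.
  \label{eq:two}
\end{equation}
In the first two steps we fix $p\in\mathcal{P}$. All estimates are uniform in $p$.

\medskip
\textbf{Step 1: Each jump gives a progression.}
A \emph{plateau} is a maximal interval of integers $T\in[0,N)$ on which $\bar f[T]$ is constant. There are at most $t+1$ plateaux. Call a plateau \emph{long} if it has at least $\rho$ elements. Define a polynomial $x\in\bF_p[z]$ of degree less than $N$ by letting $x[T]$ be the value on the last long plateau that begins at or before $T$, or $0$ if there is none. Then
\[ t_N(x)\leq t\qquad\text{and}\qquad e_N(x-\bar f)\leq(t+1)\rho\,. \]
Let $J$ be the set of $s\in[M,q^2M)$ with $x_s\neq0$.

We claim that for every $s\in J$ and every $j\geq0$ with $q^j\leq N^{1/4}$, there is $n<N$ such that
\begin{equation}
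  u_n\neq0\qquad\text{and}\qquad|\log n-\log(q^js)|\leq N^{-1/4}\,.
  \label{eq:line}
\end{equation}
Indeed, $s$ begins a long plateau. Since $s>(t+1)\rho$ there is an earlier long plateau, and the last such has a different value. Hence, within distance $(t+2)\rho$ of $s$, there are two intervals of $\rho$ integers on which $\bar f[T]$ takes different constant values. By~\eqref{eq:dilate} and~\eqref{eq:two},
\[ e_N\big(\bar f(z^{q^j})-\bar f\,\big)\leq(1+q+\cdots+q^{j-1})N^{1/10}<q^j\rho\,. \]
So for each of the two intervals there is $T<N$ such that $\lfloor T/q^j\rfloor$ lies in the interval and $\bar f[T]=\bar f[\lfloor T/q^j\rfloor]$. The partial sums at these two values of $T$ differ, so there is an index $n$ between them with $u_n\neq0$. It satisfies $n=q^js(1+O(t\rho/M))$, which proves the claim.

\medskip
\textbf{Step 2: There are many progressions.}
Say that $s,s'\in J$ are \emph{close} if $\log(s/s')$ is within $N^{-1/5}$ of an integer multiple of $\log q$. Let $J_p$ be a maximal subset of $J$ in which no two distinct elements are close. We show that $|J_p|\gg L$.

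Put $E:=q\lceil\log N\rceil^{3d+1}$. Since $\log(q^4E)=O(\log\log N)$, it is enough to derive a contradiction from the assumption that $(q^4E)^{|J_p|}\leq N^{1/20}$. Under this assumption, Dirichlet's theorem gives an integer $1\leq Q\leq N^{1/20}$ such that $Qs/(q^2M)$ is within $1/(q^4E)$ of an integer for every $s\in J_p$. Every $s'\in J$ has the form $q^js(1+O(N^{-1/5}))$ with $s\in J_p$ and $|j|\leq2$. Hence $Qs'/M$ is within $2/E$ of an integer. Put $\lambda:=\lfloor M/Q\rfloor$, so that
\[ \lambda\geq N^{2/5}\qquad\text{and}\qquad M/2\leq Q\lambda\leq M\,. \]
Since $s'/\lambda-Qs'/M=O(q^2Q/\lambda)$, every element of $J$ is within $3\lambda/E$ of a multiple of $\lambda$.

Discard the terms of $x$ of exponent at least $q^2M$, and move each term with exponent in $J$ to the nearest multiple of $\lambda$. The result is a polynomial
\[ y=w(z)+g(z^\lambda),\qquad w\in\bF_p[z],\quad\deg w<M,\quad g\in\bF_p[X], \]
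which has at most $t$ terms and satisfies $e_{q^2M}(y-\bar f)=O(t\lambda/E)$. By~\eqref{eq:poly}, \eqref{eq:dilate}, and~\eqref{eq:two},
\[ e_{q^2M}(\bar P(y))+e_{q^2M}(y(z^q)-y)=O(qt^d\lambda/E)+2N^{1/10}<\lambda\,. \]
There is thus an integer $0\leq\theta<\lambda$ such that the partial sums of both $\bar P(y)$ and $y(z^q)-y$ vanish at $\theta+i\lambda$ for all $0\leq i<q^2Q$.

Let $v\mapsto v^*$ be the linear map $\bF_p[z]\to\bF_p[X]$ that sends $z^n$ to $X^{\lceil(n-\theta)/\lambda\rceil}$. It satisfies $v^*[i]=v[\theta+i\lambda]$ and $(z^\lambda v)^*=Xv^*$. Expand $\bar P(w+Y)=\sum_{i=0}^dw_iY^i$ and define polynomials over $\bF_p[X]$ by
\[ G(Y):=\sum_{i=0}^dw_i^*Y^i\qquad\text{and}\qquad H(Y):=Y^q-Y+(w(z^q)-w)^*\,. \]
Then $G(g)=\bar P(y)^*$. Since $g(X^q)=g^q$, we also have $H(g)=(y(z^q)-y)^*$. By the choice of $\theta$,
\begin{equation}
  G(g)\equiv H(g)\equiv0\pmod{X^{q^2Q}}\,.
  \label{eq:cong}
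\end{equation}
The polynomial $G$ has degree exactly $d$ in $Y$, because $w_d$ is a non-zero constant. The coefficients of $G$ have degree at most $2dQ$ in $X$, and those of $H$ have degree at most $2qQ$. The resultant of $G$ and $H$ with respect to $Y$ therefore has degree at most $4dqQ<q^2Q$. By~\eqref{eq:cong} it is divisible by $X^{q^2Q}$, and so it is zero.

Consequently $H$ has a root $g_0$ of degree at most $d$ over $\bF_q(X)$. The roots of $H$ are the elements $g_0+c$ with $c\in\bF_q$. So $g_0$ generates a Galois extension of $\bF_q(X)$ whose group embeds in $(\bF_q,+)$, and its degree is a power of $p$. As $p>d$, we have $g_0\in\bF_q(X)$. The equation $H(g_0)=0$ then shows that $g_0$ is a polynomial of degree at most $2Q$.

In the factorisation $H(g)=\prod_{c\in\bF_q}(g-g_0-c)$, only one factor is divisible by $X$. By~\eqref{eq:cong} that factor is divisible by $X^{q^2Q}$. Thus $g$ has no term of degree strictly between $2Q$ and $q^2Q$. In other words, $y$ is congruent modulo $z^{q^2Q\lambda}$ to a polynomial $y_0\in\bF_p[z]$ of degree at most $2M$. Take $T:=\theta+(q^2Q-1)\lambda$. Then $2dM\leq T<q^2Q\lambda$, and so
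\[ 0=\bar P(y)[T]=\bar P(y_0)[T]=\bar P(y_0(1))\,. \]
This contradicts the fact that $\bar P$ has no root in $\bF_p$.

\medskip
\textbf{Step 3: The progressions have little overlap.}
Put $h:=\lfloor L/(4\,d!)\rfloor$, so that $q_p^h\leq N^{1/4}$ for all $p\in\mathcal{P}$. For $p\in\mathcal{P}$, $s\in J_p$, and $0\leq j<h$, choose an index $n(p,s,j)$ satisfying~\eqref{eq:line}. Call these indices \emph{points}, and call the set $\{n(p,s,j):0\leq j<h\}$ a \emph{line of direction $p$}. There are at most $t$ points. For fixed $p$ the indices $n(p,s,j)$ are pairwise distinct, by the definition of $J_p$. So each line has $h$ points, and each point lies on at most one line of each direction. By Step~2, the number of incidences between points and lines is
\[ I=h\sum_{p\in\mathcal{P}}|J_p|\gg\frac{L^3}{\log\log N}\,. \]
To complete the proof we show that $I\leq6t$.

Suppose not. Repeatedly delete any point that lies on at most three remaining lines and any line that has fewer than $h/2$ remaining points. This removes at most $3t+I/2<I$ incidences. We are left with a non-empty configuration in which every point lies on lines of at least four directions and every line has at least $h/2$ points.

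Fix a remaining point $n_0$. Consider walks of four steps from $n_0$, in which each step goes to a different point of a line and the four lines have distinct directions $p_1,\ldots,p_4$. There are at least $(h/2-1)^4$ such walks. If the $i$-th step changes the index $j$ by $b_i\neq0$, give the walk the label $r:=\prod_{i=1}^4q_{p_i}^{b_i}$. By unique factorisation, at most $4!$ walks share a label. By~\eqref{eq:line}, the endpoint $n$ of a walk with label $r$ satisfies
\[ |\log(n/n_0)-\log r|\leq8N^{-1/4}\,. \]
If $r\neq r'$ are two labels, then $\log(r/r')$ is a non-zero linear form in the logarithms of at most eight primes less than $\log N$, with coefficients $O(\log N)$. Theorem~\ref{thm:baker} gives
\[ |\log(r/r')|\geq\exp\big(-O((\log\log N)^9)\big)>16N^{-1/4}\,. \]
Walks with different labels therefore have different endpoints. It follows that $t\gg L^4$, contrary to the assumption that $t\leq(\log N)^3$.
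\end{proof}

\section{A Transcendence Result}
\label{sec:trans}

\begin{theorem}
\label{thm:trans}
Let $A\subseteq K$ be finite. There is a constant $C$, depending only on $\beta$ and $A$, with the following property. Let $a_1,a_2,\ldots$ be non-zero elements of $A$, let $d\geq1$, and let $0\leq n_1<n_2<\cdots$ be integers such that $n_{k+1}-n_k\geq k^{Cd}$ for all large $k$. Then
\[ \alpha:=\sum_{k=1}^\infty\frac{a_k}{\beta^{n_k}} \]
is not algebraic of degree at most $d$ over $K$. In particular, if $n_{k+1}-n_k$ grows faster than every power of $k$ then $\alpha$ is transcendental.
\end{theorem}
\begin{proof}
As before we assume that $A\subseteq\cO$. Choose a prime $\fp$ that divides neither $\beta$ nor any non-zero element of $A$. Let $\bF_\ell$ be its residue field and put $C:=2\ell+3$. Let $\bu$ be the sequence that has $a_k$ at position $n_k$ and zeros elsewhere. The hypothesis for $d$ implies that for all smaller values, so it suffices to rule out that $\alpha$ has degree exactly $d$.

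Write $I_0:=[0,n_1)$ and $I_j:=[n_j,n_{j+1})$ for $j\geq1$. The partial sums of $f$ are constant on each $I_j$. By the choice of $\fp$, their values on consecutive intervals are different modulo $\fp$.

Suppose that $d=1$. By Proposition~\ref{prop:gap} we have $f[T]=\alpha$ for all but $O(k^2)$ values $T<n_{k+2}$. For large $k$ the value of $f[T]$ is then $\alpha$ on both $I_k$ and $I_{k+1}$, which is impossible.

Suppose that $d\geq2$. Since $t(N)\leq N$, there are arbitrarily large $N$ such that $t(\ell^dN)\leq2\ell^d\,t(N)$. For such $N$ put $k:=t(N)$ and $j_0:=\lceil\sqrt k\,\rceil$. By Proposition~\ref{prop:similar}, with $q:=\ell^{\,d!}$, we have
\begin{equation}
  \bar f[T]=\bar f[\lfloor T/q\rfloor]
  \label{eq:self}
\end{equation}
for all but $O(k^{(\ell+1)d})$ values $T<N$. For $j_0\leq j<k$, the interval $I_j$ is contained in $[0,N)$ and has length at least $k^{Cd/2}$. If $N$ is large, it therefore contains some $T_j$ satisfying~\eqref{eq:self}.

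Define $\pi(j)$ by $\lfloor T_j/q\rfloor\in I_{\pi(j)}$. The function $\pi$ is non-decreasing. Moreover $\pi(j)\neq\pi(j+1)$, since $\bar f[T_j]\neq\bar f[T_{j+1}]$. Hence $\pi(j)\geq j-j_0$, and for $j_0<j<k$ we obtain
\[ q\,n_{j-j_0}\leq q\,n_{\pi(j)}\leq T_j<n_{j+1}\,. \]
Thus the sequence $n_1,\ldots,n_k$ grows by a factor of at least $q$ in every $j_0+1$ steps. As $n_k<N$, we deduce that $k=O(\sqrt k\log N)$. This says that $t(N)=O((\log N)^2)$ for arbitrarily large $N$, which contradicts Theorem~\ref{thm:general}.
\end{proof}

For $\beta=2$ and $A=\{-1,1\}$ the proof gives $C=9$. Hence for every choice of signs, $\sum_{k\geq1}\pm2^{-k^m}$ is either transcendental or of degree greater than $(m-1)/9$. Likewise $\sum_{k\geq3}\pm2^{-\lfloor k^{\log\log k}\rfloor}$ is transcendental for every choice of signs.

\section{Application to Digit Changes}
\label{sec:changes}

Let $b\geq2$ be an integer and let $\alpha=\sum_{n=0}^\infty u_nb^{-n}$ be the base-$b$ expansion of a real number, where $u_0=\lfloor\alpha\rfloor$. For $r\geq1$, count the mismatches between the expansion and its shift by $r$:
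\[ D_r(N):=\#\{n<N:u_n\neq u_{n+r}\}\,. \]
Then $D_1$ is the number of digit changes. A \emph{run} is a maximal block of equal consecutive digits.

\begin{theorem}
\label{thm:changes}
Let $\alpha$ be a real algebraic number of degree $d\geq2$, and fix $r\geq1$.
\begin{enumerate}
\item[(i)] If there is a prime $p\nmid b$ such that every prime of $\mathbb{Q}(\alpha)$ above $p$ is ramified, then $D_r(N)\gg N^c$ for some $c>0$ depending on $\alpha$, $b$, and $r$.
\item[(ii)] In all cases, $D_r(N)\gg(\log N)^3(\log\log N)^{-4}$.
\item[(iii)] In all cases, the $k$-th run has length at most $k^{Cd}$ for infinitely many $k$, where $C$ depends only on $b$.
\end{enumerate}
\end{theorem}
\begin{proof}
The sequence $v_n:=u_{n+r}-u_n$ takes finitely many values and has $D_r(N)$ non-zero terms with $n<N$. Furthermore $S_b(\boldsymbol{v})$ differs from $(b^r-1)\alpha$ by an integer, and so it generates $\mathbb{Q}(\alpha)$. Items~(i) and~(ii) follow by applying Theorems~\ref{thm:power} and~\ref{thm:general} to $\boldsymbol{v}$.

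For Item~(iii) we may assume that $0<\alpha<1$. Take $r=1$. Then $|v_n|<b$ for all $n$, and the gaps between the non-zero terms of $\boldsymbol{v}$ are the lengths of the runs after the first. The result follows from Theorem~\ref{thm:trans}.
\end{proof}

The hypothesis of Item~(i) holds if $\mathbb{Q}(\alpha)$ contains a root of a polynomial of degree at least two that is Eisenstein at a prime $p\nmid b$. It also holds if $\mathbb{Q}(\alpha)$ contains a Galois extension of $\mathbb{Q}$ whose discriminant has a prime factor not dividing $b$. By Hermite's theorem, only finitely many Galois fields of each degree are left out. Among real quadratic fields, the only exception in base $2$ is $\mathbb{Q}(\sqrt2)$, and the only exceptions in base $10$ are $\mathbb{Q}(\sqrt2)$, $\mathbb{Q}(\sqrt5)$, and $\mathbb{Q}(\sqrt{10})$.

The exponent $c$ can be read off from~\eqref{eq:explicit}. In the following examples $r=1$, $d=2$, $\delta=1$, and $q=\varpi=p$.
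\[
\begin{array}{c|c|c|c|c|c}
\alpha & b & p & \gamma & a & \text{digit changes}\\ \hline
\sqrt3 & 2 & 3 & \sqrt3 & 0 & \gg N^{1/4}\\
(1+\sqrt5)/2 & 2 & 5 & \sqrt5 & 0 & \gg N^{1/6}\\
\sqrt2 & 3 & 2 & \sqrt2 & 1 & \gg N^{1/4}\\
\sqrt3 & 10 & 3 & \sqrt3 & 2 & \gg N^{1/8}
\end{array}
\]

\end{document}
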